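\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\logic}[1]{\textsf{\upshape #1}}
\newcommand{\LL}{\logic{L}}
\newcommand{\FO}{\logic{FO}}
\newcommand{\RFO}{\logic{RFO}}
\newcommand{\coRFO}{\logic{co-RFO}}
\newcommand{\BPFO}{\logic{BPFO}}
\newcommand{\Cinf}{\logic{C}^\omega_{\infty\omega}}
\newcommand{\LA}{\logic{LA}}
\newcommand{\CLA}{\logic{CLA}}
\newcommand{\CPT}{\logic{CPT}}
\newcommand{\CPTR}{\logic{CPT+rk}}
\newcommand{\FPR}{\logic{FPR}}
\newcommand{\PTIME}{\logic{P}}
\newcommand{\AC}{\logic{AC}^0}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\CK}{\mathcal K}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\Z}{\mathbb Z}
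\newcommand{\N}{\mathbb N}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\CFI}{\operatorname{CFI}}
\newcommand{\suc}{\operatorname{succ}}
\newcommand{\tr}{^{\mathsf T}}
\renewcommand{\phi}{\varphi}

\title{Randomised First-Order Logic Cannot Be Derandomised\\ by Choiceless Linear Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Eickmeyer and Grohe showed that first-order logic with random relations defines a query outside the infinitary counting logic $\Cinf$. We prove the same for a much stronger deterministic logic. Its sentences iterate interpretations written in finite variable infinitary logic with all linear-algebraic quantifiers. The intermediate structures must have polynomial size, but the number of steps is unrestricted. This logic contains $\Cinf$, rank logic, choiceless polynomial time with counting, and choiceless polynomial time with rank operators.

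Our query is definable in randomised first-order logic with one-sided error on either side, and also in order-invariant first-order logic. It follows that choiceless polynomial time with rank operators does not capture polynomial time, and that it misses a query in uniform $\AC$. This strengthens both the separation of linear-algebraic logic from polynomial time by Dawar, Gr\"adel and Lichter and the recent separation of choiceless polynomial time from polynomial time by OpenAI.
\end{abstract}

\section{Introduction}

Random bits can be used to search and to break symmetries. A Turing machine has no need for the second use, because its input is ordered, and it is widely expected that randomised and deterministic polynomial time coincide. A logical formula has to respect the symmetries of the structure in which it is evaluated. For logics, derandomisation therefore includes the question of which symmetric operations can take the place of a random choice.

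Eickmeyer and Grohe \cite{eg11} made this question precise by giving formulas access to random relations. From first-order logic $\FO$ they obtained a logic $\BPFO$ with two-sided error and logics $\RFO$ and $\coRFO$ with one-sided error. Their main theorem says that counting cannot replace randomness: some query is definable in $\RFO$ and $\coRFO$, but not in $\Cinf$. The query is a padded form of the one of Cai, F\"urer and Immerman \cite{cfi92}, and it amounts to a system of linear equations modulo two.

The search for a logic capturing polynomial time has produced two principal ways of going beyond counting, and both were tested on queries of this kind. One is linear algebra, which leads to rank logic $\FPR$ \cite{dghl09,gp19} and its infinitary extension $\LA^\omega$ \cite{dgp19}. The other is the construction of new objects, which leads to choiceless polynomial time with counting, $\CPT$ \cite{bgs99,bgs02}. Both are now known to miss polynomial time queries. However, the known counterexample for each is solved by the other. The query that defeats $\FPR$ and $\LA^\omega$ is definable in $\CPT$ \cite{lic23,dgl23}, and the query that defeats $\CPT$ is definable in $\FPR$ \cite{oai26}.

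We prove that even the two together cannot derandomise first-order logic. We consider a logic $\CLA$, \emph{choiceless linear-algebraic logic}, in which a computation may build new structures of polynomial size for any number of steps, using formulas of $\LA^\omega$ in each step. Our main result, Theorem~\ref{thm:main}, gives a query that is definable in $\RFO$, in $\coRFO$ and in order-invariant $\FO$, but not in $\CLA$. Since $\CLA$ contains $\Cinf$, $\LA^\omega$ and $\CPT$, all the separations mentioned above follow. It also follows that $\CPT$ does not capture polynomial time even after rank operators are added.

There are two obstacles. First, the padding that makes a query easy for $\RFO$ normally makes it easy for $\CPT$, because it leaves room to enumerate all choices \cite{bgs02}. Second, lower bounds for choiceless computation work by showing that each constructed object depends only on a small part of the input, its \emph{support}. The known structures that $k$-variable linear-algebraic logic cannot distinguish are very large in terms of $k$, and they encode equations modulo a number $m$ that depends on $k$. So we need a bound on supports that depends neither on the size of the equation system nor on $m$. One construction deals with both obstacles. We pad the equation system by replacing each unknown with many copies, which are permuted by a power of the wreath product $\Z_m\wr\Z_D$ for a very large $D$. This makes room for a Boolean algebra, and it also forces every object with an orbit of polynomial size to have a support of \emph{constant} size.

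Sections~\ref{sec:prelim} and~\ref{sec:cla} introduce the logics. In Section~\ref{sec:main} we state the main theorem, define the query and prove the upper bounds. The lower bound is proved in Section~\ref{sec:lower}.

\subsection*{Related work}

The closest work is OpenAI's separation of $\CPT$ from polynomial time \cite{oai26}. We take from it the use of flows in a three-dimensional grid, the idea of attaching extra coordinates to the faces of the grid, and the strategy of using a larger nonabelian group to obtain small supports for the group of flows. That paper works with Heisenberg groups over $\mathbb F_3$ and gets supports of size $O(n\log^2 n)$ in a grid of side $n$, which is enough against counting. The wreath product construction, the constant bound and its combination with linear-algebraic quantifiers are, to our knowledge, new. We do not use any theorem of \cite{oai26}.

The one deep result on which our lower bound rests is the theorem of Dawar, Gr\"adel and Lichter \cite{dgl23}, which builds on \cite{lic23} and \cite{dgp19}. It is stated below as Theorem~\ref{thm:dgl}. Representing objects by their supports goes back to Blass, Gurevich and Shelah \cite{bgs99} and to Dawar, Richerby and Rossman \cite{drr08}, and Lemma~\ref{lem:compress} is a version of their method for interpretations. For the upper bound, we count with a Boolean algebra as in Gurevich's example of an order-invariant query (see \cite{lib04}), and we break ties with random strings as in \cite{eg11}. Limits on the power of $\BPFO$ over restricted classes of structures were proved by Eickmeyer \cite{eic11}.

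\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\ldots,n\}$ and $\Z_m=\Z/m\Z$. For a finite set $X$ and a subgroup $U\le\Z_m^X$, let $U^\perp$ be the annihilator of $U$ under $\langle y,z\rangle=\sum_{x}y(x)z(x)$. By duality for finite abelian groups, $|U^\perp|=[\Z_m^X:U]$ and $U^{\perp\perp}=U$.

\subsection{Structures and randomised logics}

Structures are finite and relational. The universe of $A$ is $V(A)$, and its size is $|A|$. A \emph{query} is an isomorphism-closed class of structures of one vocabulary. We write $\LL_1\leqq\LL_2$ if $\LL_2$ defines all queries that $\LL_1$ defines.

The following definitions are from \cite{eg11}. Let $\CQ$ be a query of vocabulary $\tau$, and let $\phi$ be a first-order sentence of vocabulary $\tau\cup\rho$, with $\rho$ disjoint from $\tau$. For a $\tau$-structure $A$, consider the probability that $\phi$ holds in a uniformly random $(\tau\cup\rho)$-expansion of $A$. Then $\phi$ defines $\CQ$ in one of the three randomised logics if this probability obeys the following bounds for \emph{all} $\tau$-structures $A$:
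\[
\begin{array}{l|ccc}
&\BPFO&\RFO&\coRFO\\\hline
A\in\CQ&>2/3&>2/3&=1\\
A\notin\CQ&\le 1/3&=0&<1/3
\end{array}
\]
A query $\CQ$ is definable in \emph{order-invariant} $\FO$ if there is a first-order sentence $\phi$ such that $A\in\CQ\iff(A,\le)\models\phi$ for all $A$ and all linear orders $\le$ of $V(A)$. Such queries are in dlogtime-uniform $\AC$ \cite{bis90}, and hence in $\PTIME$.

\subsection{Linear-algebraic logic}

Let $M_1,\ldots,M_t$ be $X\times X$ matrices and $M'_1,\ldots,M'_t$ be $X'\times X'$ matrices over a prime field $\mathbb F_p$. The two lists are \emph{similar} if there is an invertible $X'\times X$ matrix $S$ with $SM_j=M'_jS$ for all $j$. Every class $\CK$ of such lists that is closed under similarity gives a quantifier
\[
Q_\CK\,\bar x\,\bar y\,(\phi_1,\ldots,\phi_t),
\]
where $\bar x$ and $\bar y$ are tuples of variables of the same length $l$. This formula holds in $A$ if the list of $0$-$1$ matrices defined by $\phi_1,\ldots,\phi_t$ on $V(A)^l\times V(A)^l$ belongs to $\CK$.

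The logic $\LA^k$ of Dawar, Gr\"adel and Pakusa \cite{dgp19} extends $\FO$ by infinite conjunctions and disjunctions and by all these quantifiers, for all primes, and allows at most $k$ variables in a formula. (In \cite{dgp19} a quantifier may also act through an interpretation. By Lemma~\ref{lem:int} below, this affects only the number of variables.) We let $\LA^\omega=\bigcup_k\LA^k$, and we write $A\equiv_kB$ if $A$ and $B$ satisfy the same $\LA^k$-sentences.

The rank of the matrix defined by $x=y\wedge\phi(x)$ is the number of elements satisfying $\phi$. Hence $\Cinf\leqq\LA^\omega$, and $A\equiv_2B$ implies $|A|=|B|$. Formulas of rank logic $\FPR$ also translate into $\LA^\omega$ \cite{dgp19}; here $\FPR$ denotes the stronger version of \cite{gp19}, in which the prime may vary.

\section{Choiceless linear-algebraic logic}\label{sec:cla}

Gr\"adel, Pakusa, Schalth\"ofer and Kaiser \cite{gpsk15} characterised $\CPT$ by iterated interpretations. We use their format with stronger formulas, and we allow an interpretation to take several copies of its input.

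\begin{defi}
An \emph{interpretation} $\Theta$ of dimension $d\ge1$ from vocabulary $\sigma$ to vocabulary $\tau$ consists of a finite set $I$ of \emph{copies} and $\LA^\omega$-formulas of vocabulary $\sigma$
\[
\delta_i(\bar x),\qquad\varepsilon_{ij}(\bar x,\bar y),\qquad\theta^P_{i_1\ldots i_r}(\bar x_1,\ldots,\bar x_r),
\]
where the subscripts range over $I$, the symbol $P\in\tau$ has arity $r$, and all tuples have length $d$.

A \emph{name} in a $\sigma$-structure $C$ is a pair $(i,\bar a)$ with $C\models\delta_i(\bar a)$. The universe of $\Theta(C)$, which may be empty, is the set of names modulo the equivalence relation generated by the $\varepsilon_{ij}$. A tuple belongs to $P$ if it has names $(i_1,\bar a_1),\ldots,(i_r,\bar a_r)$ with $C\models\theta^P_{i_1\ldots i_r}(\bar a_1,\ldots,\bar a_r)$.

The \emph{width} of $\Theta$ is the number of distinct variables it uses, including the displayed ones.
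\end{defi}

The width bounds the dimension and the arities in $\tau$, but it does not bound the number of copies. An automorphism $h$ of $C$ acts on $\Theta(C)$ by $(i,\bar a)\mapsto(i,h\bar a)$. This gives a homomorphism $\Aut(C)\to\Aut(\Theta(C))$.

\begin{defi}
A \emph{$\CLA$-sentence} of vocabulary $\tau$ consists of an interpretation $\Lambda_{\rm init}$ from $\tau$ to some vocabulary $\sigma$, an interpretation $\Lambda_{\rm step}$ from $\sigma$ to $\sigma$, two $\LA^\omega$-sentences $\phi_{\rm halt}$ and $\phi_{\rm out}$ of vocabulary $\sigma$, a polynomial $p$, and an arbitrary time bound $t\colon\N\to\N\cup\{\infty\}$. Its \emph{run} on $A$ is the sequence
\[
A^0=A,\qquad A^1=\Lambda_{\rm init}(A^0),\qquad A^{i+1}=\Lambda_{\rm step}(A^i)\quad(i\ge1).
\]
The sentence holds in $A$ if there is an $i\ge1$ with $A^i\models\phi_{\rm halt}$, and the least such $i$ satisfies $i\le t(|A|)$, $A^i\models\phi_{\rm out}$ and $|A^j|\le p(|A|)$ for all $j\in[i]$.
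\end{defi}

\subsection{First observations}

By \cite[Theorem~1]{gpsk15}, the queries definable in $\CPT$ are exactly those defined by sentences of this form that have a polynomial time bound, a single copy, and formulas from first-order logic with the H\"artig (equicardinality) quantifier; see also \cite{gsw21}. By \emph{choiceless polynomial time with rank operators}, $\CPTR$, we mean the logic obtained by allowing $\FPR$-formulas instead. All its queries are in $\PTIME$. The following is now immediate.

\begin{obs}\label{obs:incl}
$\Cinf\leqq\LA^\omega\leqq\CLA$, \ $\CPT\leqq\CPTR\leqq\CLA$, \ and \ $\FPR\leqq\CPTR$.
\end{obs}

We shall need that formulas can be pulled back along an interpretation at a cost that does not depend on the number of copies.

\begin{lem}[Interpretation Lemma]\label{lem:int}
There is a function $\beta$ such that the following holds for all $k\ge2$ and all interpretations $\Theta$ of width at most $w$.
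\begin{enumerate}[\upshape(1)]
\item For every $\phi(x_1,\ldots,x_r)\in\LA^k$ and all copies $i_1,\ldots,i_r$ there is a formula $\phi_{i_1\ldots i_r}\in\LA^{\beta(w,k)}$ with this property: for every $C$ and all names $(i_1,\bar a_1),\ldots,(i_r,\bar a_r)$ in $C$, we have $C\models\phi_{i_1\ldots i_r}(\bar a_1,\ldots,\bar a_r)$ if and only if the named elements satisfy $\phi$ in $\Theta(C)$. In particular, $C\equiv_{\beta(w,k)}C'$ implies $\Theta(C)\equiv_k\Theta(C')$.
\item For every interpretation $\Lambda$ of width at most $k$ there is an interpretation $\Lambda\circ\Theta$ of width at most $\beta(w,k)$ such that $(\Lambda\circ\Theta)(C)\cong\Lambda(\Theta(C))$ for all $C$, by an isomorphism that commutes with $\Aut(C)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $d\le w$ be the dimension and $I$ the set of copies. We replace each of the $k$ variables by a $d$-tuple of new variables and proceed by induction on $\phi$.

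An equality says that two names are joined by an undirected $\varepsilon$-path of names. This is an infinite disjunction over the length of the path and the copies along it, and it can be written by reusing three auxiliary $d$-tuples. A relational atom needs one further auxiliary tuple for each argument, and there are at most $w$ arguments. The remaining cases use no further variables, so the total is bounded in terms of $w$ and $k$. Connectives are left as they are, and $\exists x\,\psi$ becomes $\bigvee_{i\in I}\exists\bar x\,(\delta_i(\bar x)\wedge\psi_i)$, where we suppress the copies of the other variables.

Now let $\phi=Q_\CK\,\bar x\,\bar y\,(\phi_1,\ldots,\phi_t)$, with $\bar x,\bar y$ of length $l$, and fix copies for its free variables. By an \emph{instance} we mean a structure $C$ with names from these copies for the free variables. Given an instance, let $X$ be the universe of $\Theta(C)$, let $M_1,\ldots,M_t$ be the $X^l\times X^l$ matrices defined by the $\phi_j$, and let $M_0$ be the identity matrix. Let $P$ be the $0$-$1$ matrix with row set $(I\times V(C)^d)^l$ and column set $X^l$ that has a $1$ where the row is a tuple of names for the column. Its columns are nonzero and have disjoint supports, so $P$ is injective and $P\tr$ is surjective.

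The matrix $PM_jP\tr$ repeats each entry of $M_j$ at all names of its row and column, and is zero elsewhere. Splitting it according to the copies gives $|I|^{2l}$ blocks, each indexed by $V(C)^{dl}\times V(C)^{dl}$. By induction, each block is defined by a formula that does not depend on the instance.

Suppose that for two instances the lists of all these blocks, for $0\le j\le t$, are similar. Repeating the similarity matrix along the diagonal gives an invertible $S$ with
\begin{equation}\label{eq:sim}
SPM_jP\tr=P'M'_j(P')\tr S\qquad(0\le j\le t),
\end{equation}
where primes refer to the second instance. The case $j=0$ shows that $S$ maps the image of $P$ onto the image of $P'$. Thus $SP=P'\bar S$ for an invertible $\bar S$. Substituting this in the case $j=0$ and cancelling $P'$ gives $\bar SP\tr=(P')\tr S$. Now \eqref{eq:sim} reads $P'\bar SM_jP\tr=P'M'_j\bar SP\tr$, whence $\bar SM_j=M'_j\bar S$. So $\phi$ has the same truth value in both instances.

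Let $\CK'$ be the closure under similarity of the lists of blocks of those instances in which $\phi$ is true. Then $Q_{\CK'}$, applied to the formulas defining the blocks, is the required translation.

(2) If $\Lambda$ has dimension $d'$ and copies $I'$, take dimension $dd'$ and copies $I'\times I^{d'}$. Replace each formula $\varepsilon_{ii}(\bar x,\bar y)$ of $\Lambda$ by $\varepsilon_{ii}(\bar x,\bar y)\vee\bar x=\bar y$, translate all formulas of $\Lambda$ by (1), and restrict the domain to tuples of names.
\end{proof}

\section{$\RFO$ is not contained in $\CLA$}\label{sec:main}

Our main result is the following.

\begin{thm}\label{thm:main}
There is a query $\CZ$ that is definable in $\RFO$, in $\coRFO$ and in order-invariant $\FO$, but not in $\CLA$.
\end{thm}

Together with Observation~\ref{obs:incl}, it gives:

\begin{cor}
None of the logics $\Cinf$, $\FPR$, $\LA^\omega$, $\CPT$ and $\CPTR$ contains $\BPFO$, or order-invariant $\FO$, or all queries in dlogtime-uniform $\AC$. In particular, $\CPTR$ does not capture $\PTIME$.
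\end{cor}

In this section we define $\CZ$ and prove the positive half of the theorem.

\subsection{The query}

The query is an identity test. It asks whether a sum of terms, each depending on boundedly many choices, vanishes modulo $m$ however the choices are made.

The vocabulary has six unary symbols, for \emph{literals}, \emph{clauses}, \emph{indices}, \emph{sets}, \emph{residues} and \emph{colours}. It also has binary and ternary symbols for the relations, and for the graphs of the functions, that occur in the conditions below. A structure is \emph{well-formed} if the unary symbols partition its universe into six nonempty parts and the following hold.
\begin{enumerate}[(W1)]
\item An equivalence relation partitions the literals into \emph{cells}. A binary relation says which literals a clause \emph{contains}, and each clause contains at most $18$ literals.
\item Each clause has exactly one index. If two distinct clauses have the same index, then there are distinct literals $x,x'$ in one cell such that the first clause contains $x$ and the second contains $x'$.
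\item There is a membership relation between indices and sets. Distinct sets have different members, there is an empty set $\emptyset$, and $X\cup\{i\}$ exists for every set $X$ and index $i$.
\item There are a permutation $\suc$ of the residues and a function $\mu$ from sets to residues such that $\mu(X\cup\{i\})=\suc(\mu(X))$ whenever $i\notin X$.
\item The colours are linearly ordered. A function $\gamma$ gives each ordered pair of literals a colour, and no three distinct literals satisfy $\gamma(x,y)=\gamma(x,z)=\gamma(y,z)$.
\end{enumerate}
Clearly there is a first-order sentence $\phi_{\rm wf}$ that defines the well-formed structures. By (W3), the sets form the full power set of the indices. The purpose of (W5) is to bound the number of literals in terms of an ordered set without ordering the literals themselves.

The \emph{modulus} $m$ of a well-formed structure is the length of the cycle of $\suc$ through $\mu(\emptyset)$. An \emph{assignment} is a set $\alpha$ that consists of one literal from each cell. It \emph{satisfies} a clause if all literals of the clause are in $\alpha$, and $\#(\alpha)$ denotes the number of clauses it satisfies. We let
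\[
\CZ=\{A\mid A\text{ is well-formed and }\#(\alpha)\equiv0\pmod m\text{ for all assignments }\alpha\}.
\]

\subsection{$\CZ$ is definable in $\RFO$ and $\coRFO$}

A polynomial of low degree is determined by its values on a small Hamming ball. We use the following form of this standard fact.

\begin{lem}\label{lem:ball}
Let $\alpha_0$ be any assignment in a well-formed structure $A$. If $m$ divides $\#(\alpha)$ for all $\alpha$ that differ from $\alpha_0$ in at most $18$ cells, then $A\in\CZ$.
\end{lem}

\begin{proof}
Let $\Delta$ be the set of cells in which $\alpha$ differs from $\alpha_0$. We show that $m$ divides $\#(\alpha)$ by induction on $|\Delta|$, and may assume $|\Delta|>18$. For $S\subseteq\Delta$, let $\alpha_S$ agree with $\alpha$ on $S$ and with $\alpha_0$ elsewhere. Every clause avoids some cell of $\Delta$, so its contributions to
\[
\sum_{S\subseteq\Delta}(-1)^{|S|}\,\#(\alpha_S)
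\]
cancel in pairs. Thus the sum is zero. By induction $m$ divides all terms with $S\ne\Delta$, and so it divides the remaining one.
\end{proof}

\begin{lem}\label{lem:upper}
$\CZ$ is definable in order-invariant $\FO$, in $\RFO$ and in $\coRFO$.
\end{lem}

\begin{proof}
Suppose that the structure is well-formed and that a linear order of the literals is given. Let $\alpha_0$ consist of the least literal of each cell. An assignment $\alpha$ as in Lemma~\ref{lem:ball} is obtained by choosing literals $x_1,\ldots,x_{18}$, any two of which are equal or in different cells, and substituting them into $\alpha_0$. Membership in $\alpha$ is first-order in these parameters. Hence so is the set $X$ of indices of the clauses that $\alpha$ satisfies, and $X$ is an element of the structure by (W3). We have $|X|=\#(\alpha)$ by (W2). By (W4), $m$ divides $|X|$ if and only if $\mu(X)=\mu(\emptyset)$. Let $\phi_{\rm test}$ say that this equation holds for all such $x_1,\ldots,x_{18}$. By Lemma~\ref{lem:ball}, the sentence $\phi_{\rm wf}\wedge\phi_{\rm test}$ defines $\CZ$ whichever order is given.

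To obtain an order at random, take four ternary random relations $R_1,\ldots,R_4$. If there are $t\ge1$ colours, each literal $x$ receives the string of $4t^2$ bits $R_i(x,c,c')$, where $i\in[4]$ and $c,c'$ are colours. The colours are ordered, so these strings can be compared lexicographically in $\FO$. Let $\phi_{\rm inj}$ say that distinct literals receive distinct strings, and let $\phi'_{\rm test}$ be $\phi_{\rm test}$ with the comparison of strings in place of the order.

Every colouring of the edges of a complete graph on $3\cdot t!$ vertices with $t$ colours has a monochromatic triangle \cite{gg55}. List the literals in any way, and give the edge $\{x,y\}$, with $x$ listed before $y$, the colour $\gamma(x,y)$. Then (W5) shows that the number $L$ of literals is less than $3\cdot t!\le3\cdot2^{t^2-t}$. Hence $\phi_{\rm inj}$ fails with probability at most
\[
\frac{L^2}{2}\,2^{-4t^2}\le\frac92\,2^{-2t^2-2t}\le\frac9{32}<\frac13
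\]
in every well-formed structure. It follows that $\phi_{\rm wf}\wedge\phi_{\rm inj}\wedge\phi'_{\rm test}$ defines $\CZ$ in $\RFO$, and that $\phi_{\rm wf}\wedge(\phi_{\rm inj}\to\phi'_{\rm test})$ defines it in $\coRFO$.
\end{proof}

\section{$\CZ$ is not definable in $\CLA$}\label{sec:lower}

We first construct two structures $C_0$ and $C_b$ that encode equations on a grid and agree on all sentences with a large number of variables. The inputs $A_0\in\CZ$ and $A_b\notin\CZ$ are obtained from them by one interpretation. We then show that, at every stage, the runs of a $\CLA$-sentence on $A_0$ and $A_b$ are still obtained from $C_0$ and $C_b$ by one interpretation of bounded width. Each step of the run increases the width, and small supports let us reduce it again.

\subsection{Flows in the grid}

Let $m,n\ge2$, and let $\Gamma$ be the grid graph on $V=[n]^3$. Its edges, which form the set $E$, are oriented in the direction of increasing coordinates. Its unit squares are called \emph{faces} and form the set $F$. We write $E(v)$ and $F(v)$ for the sets of edges and faces at a vertex $v$, and $F(e)$ for the set of faces at an edge $e$. Thus
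\[
|E(v)|\le6,\qquad|F(v)|\le12,\qquad|F(e)|\le4.
\]
If $z$ is a $\Z_m$-valued function defined at least on $E(v)$, then $\partial z(v)$ is the sum of $z$ over the edges leaving $v$ minus its sum over the edges entering $v$. For $z\in\Z_m^E$ we have $\sum_v\partial z(v)=0$. Conversely, on any connected graph, every function on the vertices with sum zero has the form $\partial z$, and on a tree $z$ is unique.

Let $K=\{h\in\Z_m^E\mid\partial h=0\}$ be the group of \emph{flows}. For each face $f$, fix a flow $\zeta_f$ that sends one unit around $f$. For $J\subseteq[n]$, let $E_J$ be the set of edges with an endpoint in $J^3$, so that $|E_J|\le6|J|^3$. Let $K_J$ be the group of flows that vanish on $E_J$.

\begin{lem}\label{lem:grid}
Let $J\subseteq[n]$.
\begin{enumerate}[\upshape(1)]
\item Every $z\in\Z_m^{E_J}$ with $\partial z=0$ on $J^3$ extends to a flow.
\item $K_J$ is generated by the flows $\zeta_f$ for which $f$ has no vertex in $J^3$.
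\end{enumerate}
\end{lem}

\begin{proof}
Both claims are trivial for $J=[n]$, so let $J\ne[n]$. A \emph{slab of direction} $i\in[3]$ consists of the vertices whose $i$-th coordinate lies in a given maximal interval of $[n]\setminus J$. Distinct slabs of the same direction are disjoint. Two or three slabs of different directions intersect in a nonempty box. The union of the slabs is $V\setminus J^3$, so $\Gamma-J^3$ is connected.

Moreover, every edge of $\Gamma-J^3$ lies in a slab. This is clear if one of the two coordinates that are constant along the edge is outside $J$. Otherwise both values of the remaining coordinate are outside $J$, and they are consecutive.

(1) Extend $z$ by zero. Then $\partial z$ has sum zero and vanishes on $J^3$. So $\partial z=\partial z'$ for some $z'$ supported on the edges of $\Gamma-J^3$, and $z-z'$ is the required flow.

(2) The given $\zeta_f$ lie in $K_J$. By duality, it suffices to show that every $\lambda\in\Z_m^E$ orthogonal to all of them is orthogonal to $K_J$. A closed walk in a box can be contracted by moving it across faces and cancelling backward steps. Therefore each slab $P$ carries a potential $\pi_P\colon P\to\Z_m$ with $\lambda(e)=\pi_P(u)-\pi_P(v)$ for every edge $e$ from $u$ to $v$ in $P$. The potentials of two slabs of different directions differ by a constant on their intersection.

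Fix a slab $P_0$ of direction $1$. Add constants to the potentials of all slabs of directions $2$ and $3$ to make them agree with $\pi_{P_0}$. If $Q$ has direction $2$ and $Q'$ has direction $3$, then $\pi_Q$ and $\pi_{Q'}$ agree on $P_0\cap Q\cap Q'$, and hence on $Q\cap Q'$. Now let $P$ be another slab of direction $1$. Evaluating on $P\cap Q\cap Q'$ shows that the constants $\pi_P-\pi_Q$ and $\pi_P-\pi_{Q'}$ are equal, for all such $Q$ and $Q'$. So all these constants have one value, which we subtract from $\pi_P$.

The potentials now combine to a potential $\pi$ for $\lambda$ on $\Gamma-J^3$. For $h\in K_J$ we get $\langle\lambda,h\rangle=\sum_{v\notin J^3}\pi(v)\,\partial h(v)=0$.
\end{proof}

\subsection{The grid structures}

For $b\in\Z_m^V$, let $C_b$ be the structure with universe $E\times\Z_m$ and the following relations, for all $e\in E$, $v\in V$ and $c\in\Z_m$:
\begin{align*}
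U_e&=\{e\}\times\Z_m,\\
S_c&=\{((e',a),(e',a+c))\mid e'\in E,\ a\in\Z_m\},\\
P_{v,c}&=\{((e',z(e')))_{e'\in E(v)}\mid z\in\Z_m^{E(v)},\ \partial z(v)-b(v)=c\}.
\end{align*}
Here each $E(v)$ is listed in a fixed order. The vocabulary depends on $m$ and $n$, which does no harm because these structures are only auxiliary. The group $K$ acts on $C_b$ by the automorphisms $(e,a)\mapsto(e,a+h(e))$.

\begin{lem}\label{lem:hom}
Every $K$-invariant $t$-ary relation on $C_0$ is defined by a first-order formula with at most $t+6(3t)^3$ variables.
\end{lem}

\begin{proof}
It suffices to define the orbit of one tuple $((e_1,a_1),\ldots,(e_t,a_t))$. Let $J$ be the set of coordinates of the tails of the $e_i$. Then $|J|\le3t$ and all $e_i$ are in $E_J$. By Lemma~\ref{lem:grid}(1), the orbit is defined by
\[
\exists(y_e)_{e\in E_J}\Big(\bigwedge_{v\in J^3}P_{v,0}\big((y_e)_{e\in E(v)}\big)\wedge\bigwedge_{i\in[t]}S_{a_i}(y_{e_i},x_i)\Big).\qedhere
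\]
\end{proof}

Next we recall the structures of \cite{lic23,dgl23}. Let $G$ be a connected graph, with neighbourhoods $N(u)$, and let $g\colon E(G)\to\Z_m$. The universe of $\CFI_m(G,g)$ is the disjoint union of the sets
\[
B_u=\Big\{a\in\Z_m^{N(u)}\Bigm|\sum_{v\in N(u)}a(v)=0\Big\}\qquad(u\in V(G)).
\]
Its relations are the sets $B_u$ and, for adjacent $u,v$ and $c\in\Z_m$,
\begin{align*}
L_{u,v,c}&=\{(a,a')\in B_u\times B_u\mid a'(v)-a(v)=c\},\\
I_{u,v,c}&=\{(a,a')\in B_u\times B_v\mid a(v)+a'(u)-g(uv)=c\}.
\end{align*}

\begin{thm}[Dawar, Gr\"adel and Lichter {\cite[Theorems~1 and~7]{dgl23}}]\label{thm:dgl}
For every $k$ there are a connected graph $G$, a power of two $m\ge2$, and functions $g_0,g_1\colon E(G)\to\Z_m$ with $\sum g_0\ne\sum g_1$ such that $\CFI_m(G,g_0)\equiv_k\CFI_m(G,g_1)$.
\end{thm}

In \cite{dgl23} these structures are presented in a fixed vocabulary. The sets $B_u$ and the relations $L_{u,v,1}$ appear there as unions of classes of linear preorders, on elements and on pairs, that do not depend on $g$. The union of the $I_{u,v,0}$ is a single relation. The $i$-th class of such a preorder can be defined with a constant number of variables, and so can iterated compositions of binary relations. Thus all our relations are definable from theirs with a constant number of variables and independently of $g$, and the theorem holds in the form stated.

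\begin{lem}\label{lem:equiv}
For every $k\ge2$ there are a power of two $m\ge2$, an $n\ge2$ and a $b\in\Z_m^V$ with $\sum b\ne0$ such that $C_0\equiv_kC_b$.
\end{lem}

\begin{proof}
Take $G,m,g_0,g_1$ from Theorem~\ref{thm:dgl} for $\beta(6,k)$ variables, and let $V(G)=[n]$. We give one interpretation $\Theta$ of width $6$ such that, for every $g$,
\[
\Theta(\CFI_m(G,g))\cong C_{b_g},\qquad\text{where }b_{g_0}=0\text{ and }\textstyle\sum b_g=\sum g_0-\sum g.
\]
The lemma then follows from Lemma~\ref{lem:int}, with $b=b_{g_1}$.

We embed $G$ in $\Gamma$ as a minor. The sets
\[
V_u=\{(u,j,1)\mid j\in[n]\}\cup\{(j,u,i)\mid j\in[n],\ 2\le i\le n\}\qquad(u\in[n])
\]
are connected and partition $V$. Fix a spanning tree of each. For an edge $uv$ of $G$ with $u<v$, let $e_{uv}$ be the grid edge from $(u,v,1)\in V_u$ to $(u,v,2)\in V_v$.

For $a\in B_u$, define $z_a\in\Z_m^E$ as follows. Put $z_a(e_{uv})=a(v)$ for the neighbours $v>u$ of $u$, and $z_a(e_{vu})=-a(v)$ for the neighbours $v<u$. On the spanning tree of $V_u$ take the unique values for which $\partial z_a=0$ on $V_u$; they exist because $\sum_va(v)=0$. On all other edges put $z_a=0$. Then $z_a$ is linear in $a$.

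Let $o_u\in\Z_m^E$ have the value $g(vu)-g_0(vu)$ on $e_{vu}$, for each neighbour $v<u$, and the value zero elsewhere. Let $b_g$ agree with $\partial o_u$ on $V_u$, for each $u$. Then $b_{g_0}=0$ and $\sum b_g=\sum g_0-\sum g$.

The interpretation has dimension $1$. It has a copy $(u,e,c)$ with domain $B_u$ for each $u$, each grid edge $e$ with an endpoint in $V_u$, and each $c\in\Z_m$. The name $((u,e,c),a)$ is to stand for the element
\[
\big(e,\ z_a(e)+o_u(e)+c\big)
\]
of $C_{b_g}$. Every element has a name, and membership in $U_e$ depends only on the copy. For two names $((u,e,c),a)$ and $((v,e,c'),a')$ with $u\le v$, the second value minus the first is $c'-c$ plus
\[
\begin{cases}
z_{a'-a}(e)&\text{if }u=v,\\
-\big(a(v)+a'(u)-g(uv)\big)-g_0(uv)&\text{if }uv\in E(G)\text{ and }e=e_{uv},\\
0&\text{otherwise.}
\end{cases}
\]
This is determined by the copies and the atomic formulas that hold of $(a,a')$, in a way that does not depend on $g$. So equality and the relations $S_c$ have quantifier-free definitions.

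Finally, let $v\in V_u$ be a grid vertex. Since $\partial(z_a+o_u)(v)=b_g(v)$ for all $a\in B_u$, the relation $P_{v,c}$ consists of the tuples that have names $((u,e,y(e)),a)$, for $e\in E(v)$, with one common $a$ and with $y\in\Z_m^{E(v)}$ satisfying $\partial y(v)=c$. This is a condition on the copies together with equalities between at most six variables.
\end{proof}

\subsection{Small supports allow small width}

Suppose $K$ acts on a set $X$. We call $J\subseteq[n]$ a \emph{support} of $x\in X$ if $K_J$ fixes $x$. A map is \emph{equivariant} if it commutes with $K$. The constants in the next lemma are independent of $m$, $n$ and $b$.

\begin{lem}[Compression Lemma]\label{lem:compress}
For all $s\ge1$ and $r\ge2$ there is a number $w_0(s,r)$, and for all $w$ there is a number $\kappa(s,r,w)$, with the following property. Let $C_0\equiv_{\kappa(s,r,w)}C_b$. Let $\Theta$ be an interpretation of width at most $w$ such that all relations of $\Theta(C_0)$ have arity at most $r$ and all its elements have supports of size at most $s$. Then there is an interpretation $\Theta'$ of width at most $w_0(s,r)$ with
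\[
\Theta'(C_0)\cong\Theta(C_0)\text{ equivariantly}\qquad\text{and}\qquad\Theta'(C_b)\cong\Theta(C_b).
\]
\end{lem}

\begin{proof}
Let $X$ be the universe of $\Theta(C_0)$ and let $d=6s^3$. For each $x\in X$, choose a support $J$ of size at most $s$ and a $d$-tuple $\bar u_x$ in $C_0$ that includes $(e,0)$ for all $e\in E_J$. If $h,h'\in K$ satisfy $h\bar u_x=h'\bar u_x$, then $h-h'\in K_J$, and so $hx=h'x$. Thus
\[
\pi(x,h\bar u_x)=hx\qquad(x\in X,\ h\in K)
\]
is a well-defined map onto $X$, and $\pi(x,h\bar u)=h\,\pi(x,\bar u)$.

We let $\Theta'$ have dimension $d$ and one copy for each $x\in X$. Once the copies are fixed, the domain of $\pi$, its kernel and the preimages under $\pi$ of the relations of $\Theta(C_0)$ are $K$-invariant relations on $C_0$ of arity at most $rd$. We define them by Lemma~\ref{lem:hom} and use the resulting formulas for $\Theta'$. The width of $\Theta'$ is then bounded in terms of $s$ and $r$, and $\pi$ induces an equivariant isomorphism $\Theta'(C_0)\to\Theta(C_0)$.

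It remains to transfer this isomorphism to $C_b$. For a copy $x$ of $\Theta'$ and a copy $i$ of $\Theta$, the relation
\[
\{(\bar u,\bar a)\mid\pi(x,\bar u)\text{ is defined and }(i,\bar a)\text{ is a name for it}\}
\]
on $C_0$ is $K$-invariant and has arity at most $d+w$. Let $\iota_{x,i}$ be a formula for it from Lemma~\ref{lem:hom}. In any structure, these formulas together relate names of $\Theta'$ to names of $\Theta$. Consider the sentence which says that
\begin{enumerate}[(a)]
\item every name of either interpretation is related to some name of the other, and
\item any two $r$-tuples of names that are related entry by entry denote tuples satisfying the same atomic formulas, including equalities.
\end{enumerate}
A quantifier over names is a conjunction or disjunction over copies followed by quantifiers over a tuple, and the atomic formulas are translated by Lemma~\ref{lem:int}. So the number of variables in this sentence is bounded by some $\kappa(s,r,w)$. The sentence holds in $C_0$, and hence in $C_b$. There it implies $\Theta'(C_b)\cong\Theta(C_b)$.
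\end{proof}

\subsection{The input structures}

From now on $m$ is a power of two, and $D\ge m^2$ is another power of two. For $b\in\Z_m^V$ we define a structure $A_b$ in the vocabulary of $\CZ$. The idea is that an assignment chooses a position in $\Z_D$ for every face, and that each edge has a separate unknown for every choice of positions on the faces around it.
\begin{itemize}
\item For each face $f$ there is a cell with the literals $(f,i)$, for $i\in\Z_D$. We call $f$ the \emph{site} of such a literal and $i$ its \emph{position}.
\item For each edge $e$ and each $\ell\in\Z_D^{F(e)}$ there is a cell with the literals $(e,\ell,a)$, for $a\in\Z_m$. Such a literal has \emph{site} $e$, \emph{position} $\ell$ and \emph{value} $a$.
\item The clauses are the tuples $(v,j,\ell,z)$ with $v\in V$, $\ell\in\Z_D^{F(v)}$, $z\in\Z_m^{E(v)}$ and
\[
1\le j\le\big(\partial z(v)-b(v)\big)\bmod m,
\]
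where the right-hand side is read in $\{0,\ldots,m-1\}$. This clause has index $(v,j)$. It contains the literals $(f,\ell(f))$ for $f\in F(v)$ and $(e,\ell|_{F(e)},z(e))$ for $e\in E(v)$.
\item The indices are the elements of $V\times[m-1]$, and the sets are all sets of indices. The residues are the elements of $\Z_m$, with $\suc(a)=a+1$ and $\mu(X)=|X|\bmod m$.
\item The colour $\gamma(x,y)$ records the sites of $x$ and $y$, in this order. If the sites are equal, it also records the position of $y$ minus that of $x$. If the common site is an edge and the positions are equal, it also records the value of $y$ minus that of $x$. The colours are the records that occur, in a fixed order independent of $b$.
\end{itemize}
The group $K$ acts on $A_b$. A flow $h$ adds $h(e)$ to the value of every literal with site $e$, adds $h|_{E(v)}$ to the last entry of every clause $(v,j,\ell,z)$, and fixes all other elements.

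\begin{lem}\label{lem:inputs}\leavevmode
\begin{enumerate}[\upshape(1)]
\item $A_b\in\CZ$ if and only if $\sum b=0$.
\item If $D$ is large enough in terms of $m$ and $n$, then $|A_b|\le D^{13}$.
\item There is an interpretation $\Theta_0$ of width at most $18$ such that $\Theta_0(C_b)\cong A_b$ equivariantly for all $b$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We check that $A_b$ is well-formed. Conditions (W1), (W3) and (W4) are clear. Two distinct clauses with the same index either differ in $\ell$, and then disagree in the cell of a face, or have the same $\ell$ and differ in some $z(e)$, and then disagree in the cell of $(e,\ell|_{F(e)})$. This is (W2).

For (W5), suppose $\gamma(x,y)=\gamma(x,z)=\gamma(y,z)$. Then $x$, $y$ and $z$ have the same site. By the first equation, $y$ and $z$ have the same position, and by the second $x$ has this position too. If the site is an edge, the first equation now shows that $y$ and $z$ have the same value. In either case $y=z$.

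An assignment $\alpha$ determines $\ell\in\Z_D^F$ by its choices in the cells of the faces. It determines $z\in\Z_m^E$ by its choices in the cells of the pairs $(e,\ell|_{F(e)})$. The clauses it satisfies are exactly those of the form $(v,j,\ell|_{F(v)},z|_{E(v)})$. Hence
\[
\#(\alpha)\equiv\sum_{v\in V}\big(\partial z(v)-b(v)\big)=-\sum_{v\in V}b(v)\pmod m.
\]

(2) For fixed $m$ and $n$ there are $O(D^4)$ literals, $O(D^8)$ colours, $O(D^{12})$ clauses and $O(1)$ other elements.

(3) We use dimension $6$ and pad shorter tuples by repeating their last entry. Each index, set, residue, colour and literal $(f,i)$ gets a copy of its own, in which all tuples are names and are identified. Each pair $(e,\ell)$ gets a copy with domain $U_e$. Each triple $(v,j,\ell)$ gets a copy with domain $P_{v,j}\cup\cdots\cup P_{v,m-1}$. Given the copies, containment of a literal in a clause is either constant or an equality between two entries, the graph of $\gamma$ is either constant or given by a relation $S_c$, and all other relations are constant. None of these formulas depends on $b$ or has quantifiers, and all arities are at most three.
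\end{proof}

\subsection{Supports have constant size}

The next lemma is the reason for introducing the positions. Its bound does not depend on $m$, $n$ or $D$.

\begin{lem}[Support Lemma]\label{lem:support}
Let $\Aut(A_0)$ act on a set $X$ with $|X|\le D^q$, and let $K$ act on $X$ through its action on $A_0$. Then every element of $X$ has a support of size at most $12q$.
\end{lem}

\begin{proof}
We first describe a group of automorphisms of $A_0$. Let $Y=\Z_m^{F\times\Z_D}$ and $T=\Z_D^F$. The group $T$ acts on $Y$ by $(ty)(f,i)=y(f,i-t(f))$. Let
\[
H=Y\rtimes T\cong(\Z_m\wr\Z_D)^F.
\]
An element $t\in T$ acts on $A_0$ by adding $t(f)$ to the position belonging to $f$, for every $f$, in all literals and clauses. An element $y\in Y$ acts by
\begin{align*}
(e,\ell,a)&\mapsto\Big(e,\ \ell,\ a+\sum_{f\in F(e)}y(f,\ell(f))\,\zeta_f(e)\Big),\\
(v,j,\ell,z)&\mapsto\Big(v,\ j,\ \ell,\ z+\sum_{f\in F(v)}y(f,\ell(f))\,\zeta_f|_{E(v)}\Big).
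\end{align*}
All other elements are fixed. Clauses go to clauses because $\partial\zeta_f=0$. Containment is preserved because $\zeta_f(e)=0$ for $f\notin F(e)$. Colours are preserved because positions at one site, and values in one cell, are all shifted by the same amount. Conjugating the action of $y$ by that of $t$ gives the action of $ty$. Thus $H$ acts on $A_0$ by automorphisms, and hence it acts on $X$.

Let $1_f\in Y$ be the characteristic vector of $\{f\}\times\Z_D$. It induces the same automorphism of $A_0$ as the flow $\zeta_f$. Fix $x\in X$. We show that $1_f$ fixes $x$ for all but at most $4q$ faces $f$.

Let $U\le H$ be the stabiliser of $x$, let $\bar U$ be its image in $T$, and let $W=(U\cap Y)^\perp\le Y$. The subgroup $U\cap Y$ is normal in $U$. As $Y$ is abelian, this means that $U\cap Y$ is invariant under $\bar U$. Since $T$ permutes the coordinates of $Y$, the group $W$ is invariant under $\bar U$ as well. So the $T$-orbit of any $\chi\in W$ has size at most
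\begin{equation}\label{eq:orbit}
[T:\bar U]\cdot|W|=[T:\bar U]\cdot[Y:U\cap Y]=[H:U]\le D^q.
\end{equation}

This orbit is the direct product, over all faces $f$, of the orbits of the functions $\chi(f,\cdot)\colon\Z_D\to\Z_m$ under cyclic shifts. Suppose the stabiliser of $\chi(f,\cdot)$ in $\Z_D$ has order $o$. The function is constant on the cosets of its stabiliser, so
\[
\langle\chi,1_f\rangle=\sum_{i\in\Z_D}\chi(f,i)\in o\,\Z_m.
\]
Both $o$ and $m$ are powers of two. Hence $\langle\chi,1_f\rangle\ne0$ implies $o<m$, and then the orbit of $\chi(f,\cdot)$ has more than $D/m\ge\sqrt D$ elements. By \eqref{eq:orbit}, each $\chi\in W$ therefore satisfies $\langle\chi,1_f\rangle\ne0$ for at most $2q$ faces.

Call $f$ \emph{bad} if $1_f\notin U$. Since $U\cap Y=W^\perp$, the homomorphism $\chi\mapsto\langle\chi,1_f\rangle$ is nontrivial on $W$ for every bad face $f$. It is then nonzero on at least half of $W$. Averaging over $\chi\in W$ shows that at most $4q$ faces are bad.

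Choose one vertex of each bad face, and let $J$ be the set of all their coordinates, so that $|J|\le12q$. A face $f$ with no vertex in $J^3$ is not bad, and so $\zeta_f$ fixes $x$. By Lemma~\ref{lem:grid}(2), all of $K_J$ fixes $x$.
\end{proof}

\subsection{Comparing the two runs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In view of Lemma~\ref{lem:upper}, it remains to show that a given $\CLA$-sentence does not define $\CZ$. Let $k\ge2$ bound the widths of its two interpretations and the numbers of variables in $\phi_{\rm halt}$ and $\phi_{\rm out}$. Then $k$ also bounds the arities in the structures it builds. Let $q\ge1$ be an integer such that its size bound satisfies $p(N)\le N^q$ for all $N\ge2$. Put
\[
s=12\cdot13q,\qquad w_1=\max\{18,\ w_0(s,k)\},\qquad w_2=\beta(w_1,k),
\]
\[
k^*=\max\{\beta(w_1,k),\ \beta(w_2,k),\ \kappa(s,k,w_2),\ 2\}.
\]
These numbers depend only on the sentence. Now use Lemma~\ref{lem:equiv} to choose $m$, $n$ and $b$ with $\sum b\ne0$ and $C_0\equiv_{k^*}C_b$. Finally, choose a power of two $D\ge m^2$ that is large enough for Lemma~\ref{lem:inputs}(2). Then $A_0\in\CZ$ and $A_b\notin\CZ$.

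Let $(A_0^i)_{i\ge0}$ and $(A_b^i)_{i\ge0}$ be the runs on these inputs. The group $\Aut(A_0)$, and with it $K$, acts on each $A_0^i$. Consider the following statement.
\begin{quote}
$(*_i)$\quad There is an interpretation $\Theta_i$ of width at most $w_1$ such that $\Theta_i(C_0)\cong A_0^i$ equivariantly and $\Theta_i(C_b)\cong A_b^i$.
\end{quote}
Statement $(*_0)$ is Lemma~\ref{lem:inputs}(3). With Lemma~\ref{lem:int} it gives $A_0\equiv_kA_b$, so the two inputs have the same size $N$, and $2\le N\le D^{13}$.

Assume $(*_i)$. Let $\Lambda$ be the interpretation applied in the next step, and let $\Theta=\Lambda\circ\Theta_i$. By Lemma~\ref{lem:int}(2), $\Theta$ has width at most $w_2$, we have $\Theta(C_0)\cong A_0^{i+1}$ equivariantly, and $\Theta(C_b)\cong A_b^{i+1}$. By Lemma~\ref{lem:int}(1),
\[
A_0^{i+1}\equiv_kA_b^{i+1}.
\]
So these two structures have the same size and agree on $\phi_{\rm halt}$ and $\phi_{\rm out}$. If their size is at most $p(N)$, then it is at most $D^{13q}$, and by Lemma~\ref{lem:support} every element of $\Theta(C_0)$ has a support of size at most $s$. Lemma~\ref{lem:compress} then yields $(*_{i+1})$.

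By induction, either both runs respect the size bound for ever, or both exceed it for the first time at the same stage. As long as they respect it, they agree on $\phi_{\rm halt}$ and $\phi_{\rm out}$ at every stage. They also have the same time bound $t(N)$. Hence the sentence holds in both $A_0$ and $A_b$ or in neither, and it does not define $\CZ$.
\end{proof}

\section{Summary and Open Problems}

To evaluate $\CZ$, a first-order formula needs just one arbitrary assignment to start from. Random relations supply one with high probability, and the formula can check whether they have done so. We have shown that counting, linear algebra over finite fields and the construction of structures of polynomial size cannot make up for this choice, even when they are combined and given unlimited time.

Some bound on the size is necessary, because without one a program can generate all linear orders of its input. Our proof does not show how much more than polynomial size is needed. On ordered structures every $\BPFO$-query can be decided in deterministic quasipolynomial time, by Nisan's generator \cite{nis91}. Is $\BPFO$ contained in choiceless quasipolynomial time on arbitrary structures?

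Our argument also leaves out two further candidates for a logic capturing polynomial time. Witnessed symmetric choice \cite{ls22} breaks the symmetry on which the Support Lemma relies, and for group order logic \cite{dah25} we have no counterpart of Theorem~\ref{thm:dgl}. We do not know whether either of these logics defines all queries that are definable in both $\RFO$ and $\coRFO$.

\end{document}
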